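\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\RP}{\mathbb{RP}^\infty}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Fam}{\mathrm{Fam}}
\newcommand{\Kr}{K^{\mathrm{rel}}}
\newcommand{\hq}{/\!\!/}
\newcommand{\conv}{\operatorname{conv}}

\title{Convex cubulations, flips and the $K$-theory of the reals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, in every dimension, when two cubical polytopes are related by Pachner moves along convex cubes, and when a complex of convex cubes extends to a subdivision of a given polyhedron into convex cubes. Besides the topological obstruction there is exactly one more, a sum over faces in the manner of Dehn. We compute its group of values in terms of the algebraic $K$-theory of $\R$.
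\end{abstract}
\maketitle

\section{Introduction}

A cubulated manifold has a dual hypersurface, assembled from its midcubes and immersed with normal crossings. Cubical Pachner moves preserve the cobordism class of this immersion. Funar \cite{Fun} conjectured that they preserve nothing else, and Adiprasito and Liu \cite{AL} completed the proof. For the $n$-sphere, the classes form the finite group $\pi_n^s(\RP)$.

The cubes in that theorem are combinatorial. In polytope theory and in mesh generation one asks for \emph{convex cubes}, that is, convex polytopes combinatorially equivalent to $[0,1]^n$. Their faces must stay flat, so a topological cubulation cannot simply be straightened. The first question is which cubical polytopes can be cut into convex cubes without subdividing the boundary \cite{Epp,BEE,SZ}. We answer it in all dimensions, and prove the convex counterpart of the theorem of Funar, Adiprasito and Liu.

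Let $\Sigma\subset\R^d$ be a $(d-1)$-sphere made of convex cubes, and let $G$ be a convex $d$-cube that meets $\Sigma$ in a disk made of common facets. A \emph{convex Pachner move} replaces this disk by the complementary disk in $\partial G$.

These moves have a second invariant. Let $\cA_n$ be the $\Q$-vector space generated by the oriented convex $n$-cubes, subject to two kinds of relations. An affine isomorphism $F\to F'$ gives $[F]=\pm[F']$, according to its effect on orientations; and the facets of each convex $(n+1)$-cube sum to zero. For a rational chain $z=\sum z_FF$ of convex $n$-cubes put
\[\delta(z)=\sum z_F[F]\in\cA_n.\]
For a cubical $d$-polytope $P\subset\R^d$ put $\delta(P)=\delta(\partial P)$.

\begin{thm}\label{thm:main}
For two cubical $d$-polytopes $P_0,P_1\subset\R^d$, $d\ge2$, the following are equivalent.
\begin{enumerate}
\item Their dual hypersurfaces are cobordant, and $\delta(P_0)=\delta(P_1)$.
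\item If $P_1$ is scaled and translated into the interior of $P_0$, the region between them can be cut into convex cubes without subdividing $\partial P_0$ or $\partial P_1$.
\item $\partial P_0$ and $\partial P_1$ are related by convex Pachner moves.
\end{enumerate}
A cubical polytope $P$ can be cut into convex cubes without subdividing $\partial P$ if and only if its dual hypersurface is null-cobordant and $\delta(P)=0$.
\end{thm}

The last statement extends to arbitrary polyhedra. By a \emph{topological cubulation} we mean a regular CW structure whose cells are combinatorial cubes.

\begin{thm}\label{thm:ext}
Let $X$ be a finite complex of convex polytopes and $Y$ a subcomplex consisting of cubes. Then $X$ has a subdivision into convex cubes that leaves $Y$ unchanged if and only if
\begin{enumerate}
\item[(a)] $Y$ extends to a topological cubulation of $|X|$, and
\item[(b)] $\delta(z)=0$ for every rational cycle $z$ of $Y$ that bounds in $X$.
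\end{enumerate}
If $\dim X\le3$, condition \emph{(b)} always holds.
\end{thm}

This covers every compact region of $\R^d$ bounded by a complex $Y$ of convex cubes: a suitable $X$ exists because every finite fan is contained in a complete one \cite{Roh}.

It remains to say how much $\delta$ measures. Let $\Kr_n$ be the $n$th homotopy group of the fibre of the map from the algebraic to the topological $K$-theory of $\R$. Exterior powers will be taken over $\Q$. There is a natural map $s\colon\Lambda^n\R\to\Kr_n$, which rationally lifts $\log a_1\wedge\dots\wedge\log a_n\mapsto\{a_1,\dots,a_n\}\in K_n(\R)$. Let $\Lambda^n(\R\oplus\R)^-$ be the subspace on which exchanging the summands acts by $-1$, and let $p_1,p_2$ be the maps to $\Lambda^n\R$ induced by the projections.

\begin{thm}\label{thm:group}
For $n\ge1$, the values of $\delta$ on cubical $(n+1)$-polytopes form a $\Q$-subspace $V_n\subset\cA_n$. The classes of these polytopes under convex Pachner moves correspond bijectively to
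\[\pi_n^s(\RP)\oplus V_n,\]
and there is an exact sequence
\[0\to \Kr_n/s(\Lambda^n\R)\to V_n\to\Lambda^{n-1}(\R\oplus\R)^-\xrightarrow{\,s(p_1-p_2)\,}\Kr_{n-1}.\]
In particular $V_1=V_2=0$, while $V_n$ is uncountable for $n\ge3$.
\end{thm}

So convexity adds no torsion to the problem. For example, a cubical polytope with an orientation-reversing affine symmetry has $\delta=0$, and hence has a convex cubulation as soon as it has a topological one. Although Theorems \ref{thm:main} and \ref{thm:ext} are elementary statements, our proofs of them use Suslin's theorem on the $K$-theory of $\R$ \cite{Sus}. We do not give an algorithm that decides whether $\delta$ vanishes.

In dimension three, the topological extension problem was solved by Thurston \cite{Thu} and Mitchell \cite{Mit} for balls and by Erickson \cite{Eri} for general domains. Carbonera and Shepherd \cite{CS} obtained straight edges, but not flat faces. Eppstein \cite{Epp} and Bern, Eppstein and Erickson \cite{BEE} reduced the convex problem for balls to special shapes, and \cite{BEE} also studies geometric flips. Schwartz and Ziegler \cite{SZ} realized all generic immersed surfaces in cubical $4$-polytopes.

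Our Lemma \ref{lem:horn} is a relative of the generalized Hexhoop of \cite{SZ}, which goes back to a template of Yamakawa and Shimada. The use of cubical classifying spaces for immersions follows Fenn, Rourke and Sanderson \cite{FRS}. Theorem \ref{thm:group} is analogous to the homological description of scissors congruence by Dupont and Sah \cite{Dup}.

\section{Preliminaries}

\subsubsection{Basic definitions}
A \emph{lifted cubulation} of a polytope is a subdivision into convex cubes, together with a convex \emph{height} function whose domains of linearity are the maximal cubes. Lifted cubulations restrict to faces. They are also carried along by projective transformations, if one regards heights as homogeneous functions on cones.

We use the standard patching argument (see \cite{SZ}). Suppose that the domains of linearity of a convex function $\Phi$ carry compatible lifted cubulations, with heights $\Psi$. Then $\Psi+\lambda\Phi$ is a height for their union when $\lambda$ is large.

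The \emph{dicing} of a simplex with barycentric coordinates $t_z$ is the lifted cubulation with height $\max_z t_z$. It restricts to the dicing of each face.

An \emph{affine complex} is a CW complex whose cells are convex polytopes, attached by affine isomorphisms of their faces with lower cells. Several faces of one polytope may be identified, so $\Delta$-sets are examples. A lifted cubulation of an affine complex is a compatible choice of lifted cubulations of its cells. It can be pulled back along a map that sends cells to cells by affine isomorphisms.

\subsubsection{Classifying spaces}
We write $B\cD$ for the classifying space of an essentially small category $\cD$. Natural transformations give homotopies, and Grothendieck constructions compute homotopy colimits \cite{Tho}. We need four further standard facts.
\begin{enumerate}
\item[(F1)] Let each object $e$ of $\cD$ have a subdivided polytope, functorially with respect to face embeddings. Then the category of pairs ($e$, cell of the subdivision) projects to $\cD$ by a homotopy equivalence, as it is a Grothendieck construction with contractible fibres.
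\item[(F2)] If all pullback functors of a fibred category induce isomorphisms in integral homology, then so does the map from each fibre to the homotopy fibre \cite[\S IV.5]{GJ}.
\item[(F3)] For a functor $\cD\to\mathcal I$, the space $B\cD$ is equivalent to the realization of $[m]\mapsto\coprod B\cD(I_0\to\dots\to I_m)$. Here $\cD(I_\bullet)$ is the category of lifts of the chain, with natural transformations over the identity \cite[Lemma 1.6.5]{Wal}.
\item[(F4)] Connected symmetric monoidal categories, and symmetric monoidal functors between them, give infinite loop spaces and infinite loop maps. These spaces are simple, so a homology isomorphism between them is a homotopy equivalence.
\end{enumerate}

\subsubsection{Cubes and immersions}
Let $\cC$ be the category of convex cubes, whose morphisms are affine isomorphisms onto faces. It is connected, and symmetric monoidal under products. A complex $Y$ of convex cubes has a \emph{classifying map} $c_Y\colon Y\to B\cC$, because its barycentric subdivision is the nerve of its category of faces. A cubical $(n+1)$-polytope $P\subset\R^{n+1}$ thus has a class $[P]\in\pi_nB\cC$.

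Filter $\cC$ by dimension. At each step one attaches, for each affine type of cube $F$, the homotopy orbits of $(F,\partial F)$ under the finite group $\operatorname{Aut}F$. So $H_*(B\cC;\Q)$ is computed by the chain complex of affine types of oriented cubes. Hence
\begin{equation}\label{eq:hur}
H_n(B\cC;\Q)\subset\cA_n,\qquad (c_Y)_*[z]=\delta(z).
\end{equation}

Let $\cT$ be the category whose objects are finite sets of unordered pairs of abstract rays. A morphism $\tau'\to\tau$ consists of an injection, linear identifications of the corresponding pairs, and a choice of one ray from each pair outside the image. There is a functor $\cC\to\cT$. The pairs of a cube are its pairs of opposite facets, and the ray of a facet is dual to the ray of nonnegative affine functions defining it. For a face lying in one facet of a pair, we choose the ray of the opposite facet. If we forget the linear structure of the rays, we get the category $\cT_0$ of combinatorial cubes.

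Let $\R_+$ be the group of positive reals. The objects of $\cT$ with at most one pair have as classifying space the Thom space $\Th$ of the sign line bundle over $B(\R_+^2\rtimes\mathbb Z/2)$, where the group is discrete. By allowing empty entries in an object, one sees that $B\cT$ is the homotopy colimit of the powers $\Th^J$ over finite sets $J$ and injections. Schlichtkrull's theorem \cite{Sch} evaluates this colimit for every connected based space, and gives
\[B\cT\simeq\Omega^\infty\Sigma^\infty\Th,\qquad B\cT_0\simeq\Omega^\infty\Sigma^\infty\RP.\]
The classifying map sends a point of a cube to its coordinates normal to the midcubes. This is the Pontryagin--Thom construction in the form of Koschorke and Sanderson \cite{KS}. So the image of $[P]$ in $\pi_nB\cT_0=\pi_n^s(\RP)$ is the cobordism class of the dual hypersurface.

The map $\Th\to\RP$ has a section. It is an isomorphism in homology modulo every prime, since $\R_+\cong\R$ is a $\Q$-vector space. With the Thom isomorphism this gives
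\begin{equation}\label{eq:imm}
\pi_nB\cT=\pi_n^s(\RP)\oplus\Lambda^{n-1}(\R\oplus\R)^-.
\end{equation}

\subsubsection{Relative $K$-theory}
We write $Z\hq\Gamma$ for the homotopy orbits of a space $Z$ under a group $\Gamma$ \emph{made discrete}. For a Lie group, $\overline B\Gamma=\Gamma\hq\Gamma$ is the homotopy fibre of $B\Gamma^{\rm disc}\to B\Gamma$. It depends only on the identity component; see \cite{Mil}. We abbreviate $\GL_r(\R)$ to $\GL_r$.

\begin{lem}\label{lem:stab}
Let $\Gamma$ be the group of automorphisms of a real vector space $W\oplus\R^r$ that fix $W$ pointwise. Then $\overline B\GL_r\to\overline B\Gamma$ is a homology isomorphism. The map $\overline B\GL_r\to\overline B\GL_{r+1}$ is a homology isomorphism in a range of degrees that tends to infinity with $r$.
\end{lem}

\begin{proof}
Pass to identity components. Their topological classifying spaces are simply connected and satisfy both statements. By the comparison theorem for spectral sequences, it suffices to treat the discrete groups. The central element $2\cdot\mathrm{id}$ acts on $H_j(\operatorname{Hom}(\R^r,W))=\Lambda^j\operatorname{Hom}(\R^r,W)$ by $2^{-j}$, so the rows $j>0$ of the Hochschild--Serre spectral sequence vanish. This proves the first statement. The second is homological stability for the discrete groups of matrices with positive determinant \cite{vdK,RW}.
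\end{proof}

Let $\mathbf K$ be the homotopy fibre of $(B\GL_\infty^{\rm disc})^+\to B\GL_\infty$, so that $\Kr_n=\pi_n\mathbf K$ \cite{Kar}. It is a connected infinite loop space under block sum. The map $\overline B\GL_\infty\to\mathbf K$ is a pullback of an acyclic map, hence a homology isomorphism. Suslin \cite{Sus} proved that $(B\GL_\infty^{\rm disc})^+\to B\GL_\infty$ induces isomorphisms in homology and homotopy with finite coefficients. Thus \emph{the groups $\Kr_n$ are $\Q$-vector spaces}.

For a connected infinite loop space, the counit of $(\Sigma^\infty,\Omega^\infty)$ gives a natural left inverse $\mathrm{pr}\colon\widetilde H_*(-;\Q)\to\pi_*\otimes\Q$ of the Hurewicz map. Its kernel consists of the decomposable classes. We define $s$, for $n\ge1$, as the composite
\[\Lambda^n\R=H_n(\overline B\R_+;\Q)\to H_n(\mathbf K;\Q)\xrightarrow{\mathrm{pr}}\Kr_n.\]
It rationally lifts the symbol map, because $\Sigma^\infty_+B\GL_1^{\rm disc}\to K(\R)$ is a map of ring spectra.

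\section{Filling horns}

We first reduce the geometric problem to homotopy theory. One explicit construction is needed: a polytope can always be cubulated if one of its facets is left free.

\begin{lem}\label{lem:horn}
Let $F$ be a facet of a polytope $C$. Every lifted cubulation of the complex formed by the other facets extends to $C$.
\end{lem}

\begin{proof}
We may assume $\dim C\ge2$. Send a point just beyond $F$ to infinity by a projective transformation. Then
\[C=\{(x,h):x\in F,\ 0\le h\le f(x)\},\]
where $f$ is concave and vanishes exactly on $\partial F$. Let $0$ be an interior point of $F$. The given cubulation projects to a cubulation $S$ of $F$. If $\psi$ is the given height, then $u(x)=\psi(x,f(x))-\lambda f(x)$ is a height for $S$ when $\lambda$ is large. We subtract the affine function $\lambda h$ from $\psi$, to be added back at the end, and give $F$ the lifted cubulation $(S,u)$. Now the top and the bottom of $C$ both carry $(S,u)$.

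Choose $c^\pm=(0,h^\pm)$ with $0<h^-<h^+<f(0)$, and let $C'=\frac12(C+[c^-,c^+])$. Lift $C$ to level $0$ and $C'$ to level $-1$. The lower convex hull is the graph of a convex function $\Phi$ that vanishes on $\partial C$. Its domains of linearity are $C'$ and one cell for each facet of $C'$. We cubulate them and define a height $\Psi$ on each.

\emph{Frusta.} A facet $G$ of $C$ gives the cell $\conv(G\cup\frac12(G+c))$, where $c=c^-$ if $G=F$ and $c=c^+$ otherwise. Cut it into the frusta over the cubes of $G$, and put $\Psi((1-t)y+tc)=(1-t)u(y)$ for $y\in G$.

\emph{The core.} The cell $C'$ lies over $\frac12F$ and has positive thickness everywhere. Cut it vertically along $\frac12S$, and cut each piece halfway between its top and bottom. Put $\Psi(\frac12x,h)=\frac12u(x)-\varepsilon m$, where $m$ is the vertical distance to the nearer of top and bottom. For small $\varepsilon>0$ this is a height for these cubes.

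\emph{Wedges.} A facet $E$ of $F$ gives the cell of all points
\[\big(1-\tfrac{p+q}2\big)y+\tfrac p2c^++\tfrac q2c^-,\qquad y\in E,\quad p,q\ge0,\quad p+q\le1.\]
Here $p$ and $q$ are affine functions on the cell. On the triangle of pairs $(p,q)$ consider
\[\theta=\max\{-3p,\,-3q,\,p-1,\,q-1,\,-\tfrac23\}.\]
The first four terms give the triangles joining $(\frac14,\frac14)$ to the edges of the cycle $(0,0),(1,0),(\frac12,\frac12),(0,1)$. The last term cuts off their common apex. So $\theta$ has five convex quadrilaterals as its domains of linearity, and it equals $-\min(p,q)$ on the boundary. Cut the wedge by requiring $y$ to lie in a cube of $S$ and $(p,q)$ in one of these quadrilaterals. The pieces are convex cubes, with height
\[\Psi=\big(1-\tfrac{p+q}2\big)u(y)+\varepsilon\tfrac{h^+-h^-}2\,\theta(p,q).\]

A wedge meets the frusta where $p=0$ or $q=0$, and there $\theta=0$. It meets the core where $p+q=1$, and there $m=\frac12(h^+-h^-)\min(p,q)$. So the cubulations and heights agree on all intersections, and they restrict to $(S,u)$ on top and bottom. Adding a large multiple of $\Phi$ finishes the proof.
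\end{proof}

Thus lifted cubulations extend along elementary expansions. In particular, the $\Delta$-set $L$ whose $n$-simplices are the lifted cubulations of $\Delta^n$ satisfies the Kan condition. A lifted cubulation of a $\Delta$-set is the same as a $\Delta$-map to $L$. By Rourke and Sanderson \cite[Theorem 5.3]{RS}, a continuous map from a $\Delta$-set to a Kan $\Delta$-set is homotopic to a $\Delta$-map, relative to any subcomplex on which it already is one.

To pass from polytopes to simplices we use a cylinder. For a polytope $G$, let $M(G)$ be the complex of free joins $F*b_{F_1}*\dots*b_{F_m}$. Here $F\subseteq F_1\subsetneq\dots\subsetneq F_m$ are faces of $G$, only $F$ may be empty, $m\ge0$, and the $b_{F_i}$ are new vertices. For an affine complex $X$ these complexes glue to a complex $M(X)$, which contains $X$ and its barycentric subdivision $X'$.

\begin{lem}\label{lem:cyl}
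If $Y$ is a subcomplex of $X$, then every lifted cubulation of $X\cup M(Y)$ or of $X'\cup M(Y)$ extends to $M(X)$.
\end{lem}

\begin{proof}
It suffices to show that $M(G)$ collapses to $M(\partial G)\cup G$ and to $M(\partial G)\cup G'$. By induction on dimension, $M(\partial G)$ collapses to $\partial G$ and to $(\partial G)'$. Now $M(G)$ is the cone from $b_G$ over $M(\partial G)\cup G$. This base is collapsible, so the cone collapses to it. Alternatively, remove the free face $G$ together with $G*b_G$. The remaining cone over $M(\partial G)$ collapses to $M(\partial G)\cup(b_G*(\partial G)')$.
\end{proof}

\begin{prp}\label{prp:h}
Let $X$ and $Y$ be as in Theorem \ref{thm:ext}. If $c_Y$ extends continuously to $X$, then $X$ has a lifted cubulation that leaves $Y$ unchanged and has height $1$ on $Y$.
\end{prp}

\begin{proof}
For a functor $G\colon\Pi\to\cC$, let $H(\Pi)$ be the homotopy colimit of the cubes $G(p)$, formed without collapsing degeneracies. It is an affine complex with a cell $F\times\Delta^m$ for each chain $p_0\to\dots\to p_m$ and each face $F$ of $G(p_0)$. It is homotopy equivalent to $B\Pi$.

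Let $\Pi$ be the face poset of $Y$, and let $D$ be the contractible $\Delta$-set of all finite sequences in $\Pi$. The inclusion $H(\Pi)\subset Y\times D$ is a homotopy equivalence. Hence
\[Z=(Y\times D)\cup_{H(\Pi)}H(\cC)\]
is equivalent to $B\cC$, and the map $Y=Y\times\{\text{vertex}\}\to Z$ represents $c_Y$.

Every cell of $Z$ is the product of a cube and a simplex. Dicing the simplices gives a lifted cubulation of $Z$. Extend it to $M(Z)$ and pull it back to $M(Y)$. The resulting $\Delta$-map $Y'\to L$ factors through $Z'$, so by hypothesis it extends continuously to $X'$. It therefore extends as a $\Delta$-map. We now have a lifted cubulation of $X'\cup M(Y)$. Extend it to $M(X)$ and restrict it to $X$.
\end{proof}

\begin{prp}\label{prp:real}
Every element of $\pi_nB\cC$, $n\ge1$, is the class of a cubical $(n+1)$-polytope.
\end{prp}

\begin{proof}
The cubes of the diced complex $H(\cC)$ are products, so its classifying map is a product of two maps in the $H$-space $B\cC$. The first is the equivalence $H(\cC)\simeq B\cC$. The second factors through the $\Delta$-set with one simplex in each dimension, which is contractible. So the classifying map is an equivalence. By Lemma \ref{lem:cyl} it factors, up to homotopy, through $L$. Hence every element of $\pi_nB\cC$ comes from a $\Delta$-map $\partial\Delta^{n+1}\to L$, that is, from a lifted cubulation of $\partial\Delta^{n+1}$.

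Place the origin inside $\Delta^{n+1}$, let $\gamma$ be its gauge function, and extend the height $\psi$ homogeneously. For small $\varepsilon>0$, the set $P=\{\gamma+\varepsilon\psi\le\frac12\}$ is a cubical polytope inside $\Delta^{n+1}$. The radial frusta between $\partial P$ and the cubulated $\partial\Delta^{n+1}$ are convex cubes, so the two spheres have the same class.
\end{proof}

\section{The space of convex cubes}

We now show that the homotopy fibre of $B\cC\to B\cT$ is $\mathbf K$. To this end we enlarge $\cC$ by convex realizations of products of simplices, which we describe by their Gale duals. The simplex factors let the Gale vectors move continuously, and dicing removes these factors again.

\subsubsection{Systems}
For $\tau\in\cT$ with set of pairs $J$, let $A_\tau$ be the direct sum of the $2|J|$ lines spanned by its rays. A \emph{system} $e$ over $\tau$ consists of
\begin{itemize}
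\item a finite set $I$ of \emph{colours}, and a real vector space $U$ of dimension $|J|+|I|$;
\item a linear map $a\colon A_\tau\oplus\R\to U$, for which we write $b=a(0,1)$;
\item a nonempty finite family $S_i$ of vectors of $U$ for each $i\in I$, with repetitions allowed.
\end{itemize}
A \emph{transversal} picks a member of each $S_i$, and the image of a generator of one ray of each pair. We require each transversal to be \emph{feasible}, that is, to be a basis of $U$ in which $b$ has positive coordinates.

Feasibility of $(z_1,\dots,z_k)$ says that $b,-z_2,\dots,-z_k$ is a basis in which $z_1$ has positive coordinates. So it is an open condition, convex in each vector separately.

The polytope of the system is
\[P(e)=\Big\{(t_0,t)\in A_\tau\oplus\bigoplus_i\R^{S_i}:\ t_0,t\ge0,\ \ a(t_0,0)+\sum_z t_zz=b\Big\}.\]
Its coordinates come in blocks, one for each pair and one for each colour. Choose a ray in the orthant of each block. By separate convexity their images form a feasible basis, so the product of these rays contains exactly one point of $P(e)$, and no block of that point vanishes. Hence normalizing the blocks is a homeomorphism from $P(e)$ to a product of simplices. More generally, choose a nonzero polyhedral cone in each block orthant. Their product meets $P(e)$ in a polytope that is combinatorially the product of their cross-sections.

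A morphism $e'\to e$ consists of a morphism $\tau'\to\tau$, injections $I'\to I$ and $S'_i\to S_i$ for $i\in I'$, and a chosen member of $S_i$ for each $i\notin I'$. We require $U'$, with all its data, to be identified with the quotient of $U$ by the chosen rays and vectors. Such a morphism embeds $P(e')$ as a face of $P(e)$.

Systems form a connected category $\cE$, symmetric monoidal under direct sum. The monoidal functor $\cE\to\cT$ is fibred: one pulls back by dividing out the chosen rays. We call its fibres $\cF_\tau$.

A system is \emph{reduced} if $|S_i|\ge2$ for all $i$. A reduced system is the same as a convex polytope $C$ that is combinatorially a product of simplices, with some of its interval factors \emph{marked}, and with a chosen defining function for each facet that belongs to an unmarked factor. Indeed, the facet functions embed $C$ in an orthant. One takes for $U$ the quotient of the ambient space by the directions of $C$, and for $b$ the class of $C$. Marked factors become pairs and the others become colours. In particular, $\cC$ is equivalent to the subcategory of systems without colours.

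\subsubsection{The fibres}
Let $\Omega\subset U^I$ be open, and convex in each variable separately. Let $\Fam(\Omega)$ be the category of tuples $(S_i)_{i\in I}$ of nonempty finite families with $\prod S_i\subset\Omega$, with injections of families as morphisms.

\begin{lem}\label{lem:fam}
The natural maps $B\Fam(\Omega)\leftarrow\operatorname{hocolim}\prod\conv S_i\to\Omega$ are weak equivalences.
\end{lem}

\begin{proof}
For the left map this holds because convex sets are contractible. Cover $\Omega$ by the products $O\subset\Omega$ of nonempty open convex sets. This cover is closed under nonempty finite intersections. By compactness of $\prod\conv S_i$, the subcomplexes $B\Fam(O)$ cover $B\Fam(\Omega)$, with the same pattern of intersections. Each of them is contractible, by disjoint union with a fixed object. The claim follows by comparing the two covers.
\end{proof}

Call a system \emph{free} if $a$ is injective. Let $\cE(I)$ be the category of free systems with colour set $I$, with the morphisms that are the identity on $I$. It is also fibred over $\cT$, with fibres $\cF_\tau(I)$.

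\begin{prp}\label{prp:fib}
Fix $k$ and $q$. If $|I|$ is large and $\tau$ has at most $k$ pairs, then $\cF_\tau(I)\to\cF_\tau$ is a homology isomorphism in degrees at most $q$. All pullback functors $\cF_\tau\to\cF_{\tau'}$ are homology isomorphisms, and $B\cF_\varnothing\simeq\mathbf K$.
\end{prp}

\begin{proof}
\emph{Step 1: stabilization.} For $n>2k$, let $\cF^n_\tau\subset\cF_\tau$ be the full subcategory of free systems with at least $n$ colours. Choose generators of the rays of $\tau$, and define an injection $\ell\colon A_\tau\oplus\R\to\R^n$ by
\[\ell(t,v)=(v-t_1,\dots,v-t_{2|J|},v,\dots,v).\]
For a system $e$, let $e^+$ have the space $U\oplus\R^n$, the map $(a,\ell)$, the old families in $U\oplus0$, and $n$ new colours, each containing one unit vector of $\R^n$. The new coordinates of $b$ are $1+t_j$ or $1$, so $e^+$ is a system. Dividing out the new vectors gives a natural morphism $e\to e^+$. So $\cF^n_\tau\to\cF_\tau$ is a homotopy equivalence.

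\emph{Step 2: decomposition.} Apply (F3) to the functor from $\cF^n_\tau$ to the category $\mathcal I_n$ of finite sets of size at least $n$ and injections. Consider a lift $e_0\to\dots\to e_m$ of a chain $I_\bullet$. Discard all members of the families except the images of those of $e_0$ and the images of the chosen ones. This gives a natural deformation onto a simplicial subcategory of \emph{minimal} lifts.

A minimal lift is determined by $e_m$, in which each colour of $I_m\setminus I_0$ has a single vector. Since $e_0$ is free, these vectors and $a$ embed
\[W=A_\tau\oplus\R\oplus\R^{I_m\setminus I_0}\]
in $U$, with codimension $r=|I_0|-|J|-1$. So we may take $U=W\oplus\R^r$, with automorphism group $\Gamma$ as in Lemma \ref{lem:stab}. Let $\Fr\subset U^{I_0}$ be the set of choices of one vector for each colour of $I_0$ that make all transversals feasible. By Lemma \ref{lem:fam}, the space of lifts is naturally equivalent to $\Fr\hq\Gamma$.

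\emph{Step 3: the orbit space.} Let $\overline N$ be the space of isomorphism classes in $\cF_\tau$ of systems with a single vector of each colour in $I_m$, where isomorphisms fix the colours. Using one transversal as a basis identifies $\overline N$ with an open set in a Euclidean space, with coordinates given by $b$ and the remaining $|J|$ generators. It is contractible: slide each remaining generator linearly to its partner, and then slide $b$ to $(1,\dots,1)$. (Without colours, this is the contractibility of the realization space of the cube, proved in \cite{AKN}.)

A point of $\overline N$ is a convex cube $F\subset A_\tau$ together with positive affine functions $t_i$ on $F$, for $i\in I_m$. The map $W\to U$ is injective precisely when the $t_i$ with $i\in I_0$ span all affine functions on $F$. This fails on a closed semialgebraic set of codimension $|I_0|-|J|$. Let $N$ be its complement. Then $\Fr\to N$ is a principal bundle for the Lie group $\Gamma$, and the connectivity of $N$ tends to infinity with $n$. Hence so does the connectivity of any orbit map $\Gamma\to\Fr$. By Lemma \ref{lem:stab}, for large $n$ every orbit map
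\begin{equation}\label{eq:orbit}
\overline B\GL_r\to\Fr\hq\Gamma
\end{equation}
is a homology isomorphism in degrees at most $q$.

\emph{Step 4: comparison.} The face maps in Step 2 divide out fixed vectors or release fixed vectors. So do the pullback functors $\cF_\tau(I)\to\cF_{\tau'}(I)$. Each of them gives a map $\Fr\to\Fr'$ that is equivariant for a homomorphism $\Gamma\to\Gamma'$, and this homomorphism restricts to a standard inclusion $\GL_r\to\GL_{r'}$. By \eqref{eq:orbit} and Lemma \ref{lem:stab}, all these maps are homology isomorphisms in degrees at most $q$.

The category $\mathcal I_n$ is contractible, by disjoint union with a fixed set. The spectral sequence of the simplicial space in Step 2 now gives the first assertion. The second follows, since $k$ and $q$ were arbitrary.

For $\tau=\varnothing$, take $U=\R b\oplus\R^r$ and the orbit of the frame $(b-\sum e_i,e_1,\dots,e_r)$. This gives maps $\overline B\GL_r\to B\cF_\varnothing$. They are compatible with stabilization up to homotopy, since the fixed vector $e_{r+1}$ can be divided out. We obtain a homology isomorphism $\overline B\GL_\infty\to B\cF_\varnothing$. As $\mathbf K$ and $B\cF_\varnothing$ are simple, obstruction theory extends it to an equivalence $\mathbf K\to B\cF_\varnothing$.
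\end{proof}

A direct sum of two of these orbit maps is an orbit map of a block diagonal subgroup. So the last equivalence respects Pontryagin products, and therefore commutes with $\mathrm{pr}$.

\subsubsection{Back to cubes}

\begin{prp}\label{prp:dice}
The inclusion $\iota\colon B\cC\to B\cE$ is a homotopy equivalence.
\end{prp}

\begin{proof}
Dicing the block of every colour subdivides $P(e)$ into convex cubes, naturally in $e$. By (F1) this gives a map $\rho\colon B\cE\to B\cC$ with $\rho\iota\simeq\mathrm{id}$. By (F4) it suffices to show that $\iota\rho$ is the identity in homology.

Every homology class of $B\cE$ is supported over the objects $\tau$ with a bounded number of pairs. By Proposition \ref{prp:fib}, applied fibrewise, it comes from some $B\cE(I)$. So it suffices to show that $\iota\rho$ is homotopic to the inclusion on $B\cE(I)$.

Let $\cE'(I)$ be defined like $\cE(I)$, but with a partition $S_i=S_i^0\sqcup S_i^1$ of each family, to be respected by morphisms. Let $j_0,j_1\colon\cE(I)\to\cE'(I)$ put all members into $S^0_i$ and into $S^1_i$, respectively. Both have a natural transformation to the functor that puts a copy of $S_i$ into each part. So $j_0\simeq j_1$.

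On the orthant of colour $i$, put
\[\sigma=\sum_{z\in S_i^0}t_z,\qquad\mu=\max\big(\{\sigma\}\cup\{t_z:z\in S_i^1\}\big).\]
The set $\{\mu\le1\}$ is the product of a simplex and the cube $[0,1]^{S_i^1}$. Subdivide the orthant by the cones over those faces of this product that miss the origin. The function $\mu$ is linear on each of them. Doing this for all colours subdivides $P(e)$ into convex polytopes that are combinatorially products of simplices.

Mark the interval factors that come from the pairs of $\tau$ or from the cubes $[0,1]^{S_i^1}$. For the simplex factor of colour $i$, use the defining functions $t_z$, $z\in S_i^0$, and $\mu-\sigma$. Each cell is now a reduced system, compatibly with faces and with morphisms. By (F1) we get a map $\rho'\colon B\cE'(I)\to B\cE$.

By construction $\rho'j_1$ is the restriction of $\iota\rho$. For $j_0$ the subdivision is trivial, and the reduced system of a face of $P(e)$ has a natural morphism to $e$. So $\rho'j_0$ is homotopic to the inclusion.
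\end{proof}

\begin{prp}\label{prp:seq}
There is a long exact sequence
\[\cdots\to\pi_{n+1}B\cT\xrightarrow{\partial}\Kr_n\to\pi_nB\cC\to\pi_nB\cT\xrightarrow{\partial}\Kr_{n-1}\to\cdots.\]
In terms of \eqref{eq:imm}, the map $\partial$ vanishes on the finite summand and is a nonzero rational multiple of $s(p_1-p_2)$ on the other.
\end{prp}

\begin{proof}
By Proposition \ref{prp:fib}, (F2) and (F4), the maps $B\cF_\varnothing\to B\cE\to B\cT$ form a fibre sequence of infinite loop spaces. With Proposition \ref{prp:dice} this gives the exact sequence. The map $\partial$ kills torsion because $\Kr_n$ is a $\Q$-vector space.

Let $\tau$ have one pair, with generators $x,y$. Take $U=A_\tau\oplus\R$, $a=\mathrm{id}$ and two colours. The set $\Fr$ contains the frame $(b+x-2y,\ b-2x+y)$. The group $\R_+^2\subset\operatorname{Aut}\tau$ acts on $\Fr$ by scaling $x$ and $y$, and the orbit of this frame gives a map $\overline B\R_+^2\to\Fr\hq\R_+^2\to B\cE$.

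The two morphisms $\varnothing\to\tau$ extend it to a map $\overline B\R_+^2\times[-1,1]\to B\cE$ with both ends in $B\cF_\varnothing$. Its projection to $\Th\subset B\cT$ comes from the double cover of the disk bundle. At one end $y$ is divided out, and at the other $x$. After moving the frames along paths, the end maps are thus the two projections $\overline B\R_+^2\to\overline B\R_+$, followed by the standard map to $\mathbf K$.

A class $\alpha\in\Lambda^n(\R\oplus\R)^-\subset H_n(\overline B\R_+^2;\Q)$ therefore gives a class in $H_{n+1}(B\cE,B\cF_\varnothing;\Q)$. Its image in $\widetilde H_{n+1}(\Th;\Q)$ corresponds to $\alpha$, and its boundary is the image of $\pm(p_1-p_2)\alpha$. Since $\mathrm{pr}$ comes from a map of cofibre sequences of spectra, it commutes with boundary maps. The formula follows.
\end{proof}

\section{Convex Pachner theorem}

Let $V_n'$ be the kernel of $\pi_nB\cC\to\pi_n^s(\RP)$. By Proposition \ref{prp:seq} this map is onto, and $V'_n$ fits into the exact sequence of Theorem \ref{thm:group}. So $V'_n$ is a $\Q$-vector space, and
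\[\pi_nB\cC\cong\pi_n^s(\RP)\oplus V'_n.\]
The rational Hurewicz map of $B\cC$ has the left inverse $\mathrm{pr}$, so it is injective on $V_n'$. By \eqref{eq:hur} it sends $[P]$ to $\delta(P)$. Hence \emph{the class $[P]$ determines, and is determined by, $\delta(P)$ and the cobordism class of the dual hypersurface.}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Condition (1) says that $[P_0]=[P_1]$. A convex cubulation of the region between the polytopes gives a homotopy of classifying maps, and so does a convex Pachner move. So each of (2) and (3) implies (1).

Assume (1), and suppose first that $P_1$ lies in the interior of $P_0$. Lift $P_0$ to level $0$ and $P_1$ to level $-1$, and let $\Phi$ be the function given by the lower convex hull. Its domains of linearity other than $P_1$ form a complex $X\cong S^{d-1}\times[0,1]$ with boundary $Y=\partial P_0\cup\partial P_1$. Proposition \ref{prp:h} gives a lifted cubulation of $X$, with height $\psi$ equal to $1$ on $Y$. This proves (2).

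Extend $\psi$ by $1$ over $P_1$. For large $\lambda$, the set
\[\{(x,h):x\in P_0,\ \psi(x)+\lambda\Phi(x)\le h\le1\}\]
is a $(d+1)$-polytope whose facets are copies of $P_0$, of $P_1$ and of the cubes. By Bruggesser and Mani \cite{BM}, it has a shelling that begins with $P_1$ and ends with $P_0$. Each intermediate step attaches a convex cube to a ball along a disk, which is a convex Pachner move on the boundary of the ball. This proves (3) for nested polytopes. In general, compare both $P_0$ and $P_1$ with a large homothetic copy of $P_1$.

The last statement follows from Proposition \ref{prp:h} with $X=P$ and $Y=\partial P$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:group}}]
By Theorem \ref{thm:main} and Proposition \ref{prp:real}, the classes of polytopes correspond bijectively to $\pi_nB\cC$, and the Hurewicz map identifies $V'_n$ with $V_n$. This gives the bijection and the exact sequence.

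For $n=1,2$ we have $\Kr_n=K_n(\R)\otimes\Q$, because $\pi_jB\GL_\infty$ is finite for $j\le3$. So $s$ is bijective for $n=1$. It is onto for $n=2$, because $K_2$ of a field is generated by symbols and symbols containing $-1$ are torsion. Hence $V_1=V_2=0$. For $n\ge3$, both $p_1$ and $p_2$ vanish on the summands $\Lambda^i\R\otimes\Lambda^j\R$ of $\Lambda^{n-1}(\R\oplus\R)$ with $i,j>0$. The anti-invariant part of their sum is uncountable.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:ext}}]
Both conditions are clearly necessary. For the converse, regard $\mathrm{pr}\colon H_n(B\cC;\Q)\to V_n$ as a class $v_n\in H^n(B\cC;V_n)$. The map
\[B\cC\to B\cT_0\times\prod_{n\ge3}K(V_n,n)\]
is an isomorphism on all homotopy groups. So $c_Y$ extends to $X$ as soon as each of its components does. The first component extends by (a). By (b) and \eqref{eq:hur}, the class $c_Y^*v_n$ vanishes on the kernel of $H_n(Y;\Q)\to H_n(X;\Q)$, so it extends as well. Now apply Proposition \ref{prp:h}.

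Finally, $V_1=V_2=0$ implies $\widetilde H_n(B\cC;\Q)=0$ for $n\le2$. If $\dim X\le3$, no nonzero cycle of higher dimension bounds in $X$. So (b) holds in this case.
\end{proof}

\end{document}
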